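\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Ob}{\mathcal O}
\newcommand{\ind}{\mathbf 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jp}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
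\title{Observable sets for Schr\"odinger equations with\\
subquadratic and quadratic power potentials in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation for $H_m=-\Delta+|x|^{2m}$ on $\R^d$,
with $d\ge1$ and $0\le m\le1$. Call a set $T$-thick if every classical
trajectory, during the time $T$, sees a definite amount of it within a bounded
distance. This is necessary for observability in time $T$. We prove that for
every measurable set it implies observability in time $T$ with an arbitrarily
small loss of derivatives. There is no loss if the indicator function has any
positive amount of uniform fractional regularity. For such sets we therefore
obtain a characterization of observability, with the exact minimal time, in
every dimension. For $m\le1/2$ the condition is ordinary thickness. The proof
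propagates smallness through all spatial scales by means of a Poisson
inequality in time, the large sieve, and decoupling.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Problems}
Let $d\ge1$ and $0\le m\le1$, and consider
\begin{equation}
i\partial_tu=H_mu,\qquad u(0)=f\in L^2(\R^d),\qquad H_m=-\Delta+|x|^{2m}.
\end{equation}
Up to a phase, $m=0$ is the free equation, and $m=1$ is the harmonic
oscillator. We write $U_m(t)=e^{-itH_m}$, $D=-i\nabla$ and
$\jp x=(1+|x|^2)^{1/2}$.

\begin{definition}[Observation]
A measurable set $E\subset\R^d$ is observable in time $T$ if there is $C$ with
\begin{equation}\label{equ-obs}
\norm f_2^2\le C\,\Ob_T(f),\qquad
\Ob_T(f):=\int_0^T\norm{\ind_EU_m(t)f}_2^2\,dt,
\end{equation}
for all $f\in L^2(\R^d)$. The infimum of these times is $T_{\min,m}(E)$.
\end{definition}

The problem is to decide from the geometry of $E$ whether \eqref{equ-obs}
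holds, and to find $T_{\min,m}(E)$. The known characterizations concern $d=1$.
We treat all dimensions.

\subsection{Main results}
Put $V(x)=\jp x^{2m}$. For $\rho\in\R^{2d}$ let
$\rho(t)=(x_\rho(t),\xi_\rho(t))$ solve $\dot x=2\xi$, $\dot\xi=-\nabla V(x)$
with $\rho(0)=\rho$.

\begin{definition}[Thickness]
A measurable set $E$ is thick if $\inf_x|E\cap B(x,R)|>0$ for some $R$. It is
$T$-thick if there are $R,\gamma>0$ such that
\begin{equation}\label{equ-tt}
\int_0^T|E\cap B(x_\rho(t),R)|\,dt\ge\gamma\qquad(\rho\in\R^{2d}).
\end{equation}
\end{definition}

\begin{definition}[Fractional regularity]
A measurable set $E$ is regular if, for some $s,C>0$,
\begin{equation}\label{equ-reg}
|(E\mathbin\triangle(E+y))\cap B(x,1)|\le C|y|^s\qquad(x,y\in\R^d).
\end{equation}
\end{definition}
The exponent $s$ may be arbitrarily small. Any union of balls of a fixed radius
is regular. So is any set whose indicator lies in a uniformly local Sobolev
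space of positive order, and such a set can be nowhere dense.

\begin{theorem}\label{thm-r}
Let $d\ge1$, $0\le m\le1$ and $T>0$. Every measurable set that is observable in
time $T$ is $T$-thick. If $E$ is regular, then
\[
E\text{ is observable in time }T\quad\Longleftrightarrow\quad E\text{ is $T$-thick}.
\]
In particular, $T_{\min,m}(E)=\inf\{T>0:E\text{ is $T$-thick}\}$ for regular $E$.
\end{theorem}

\begin{theorem}\label{thm-m}
Let $d\ge1$, $0\le m\le1$, and let $E$ be any measurable $T$-thick set. For
every $\varepsilon>0$ there is $C$ such that
\begin{equation}\label{equ-loss}
\norm{(1+H_m)^{-\varepsilon}f}_2^2\le C\,\Ob_T(f)\qquad(f\in L^2(\R^d)).
\end{equation}
\end{theorem}
By duality, \eqref{equ-loss} says that every state in $D(H_m^\varepsilon)$ can
be driven to zero in time $T$ by a control in $L^2((0,T)\times E)$.

\begin{corollary}\label{cor}
Let $d\ge1$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
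\item For $0\le m\le1/2$, a regular set is observable in some time if and only
if it is thick. It is then observable in every time.
\item For the free equation, a measurable set is thick if and only if
\eqref{equ-loss} holds for some $T,\varepsilon>0$. It then holds for all
$T,\varepsilon>0$.
\end{enumerate}
\end{corollary}

\begin{remark}
For the harmonic oscillator, \eqref{equ-tt} is a condition on the ellipses
$x\cos2t+\xi\sin2t$. We do not decide whether one can take $\varepsilon=0$ in
Theorem~\ref{thm-m} when $d\ge2$ and $E$ has no regularity at all.
\end{remark}

\subsection{Earlier work and proof strategy}
On the line, thickness characterizes observability of the free equation
\cite{HWW,MPS}, in any time \cite{SSY}. Huang--Wang--Wang \cite{HWW} also
settled $m=1$, and Chen--Liu--Liu \cite{CLL} settled $m=1/2$. Wang \cite{Wang}
completed the range $0<m\le1$, and determined the minimal time up to constants
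for $1/2<m<1$. That paper is our starting point. Its proofs use ordinary
differential equations and eigenvalue gaps, which are not available for
$d\ge2$.

For the free equation with $d\ge2$, thickness is necessary \cite{MPS}.
Observability is known from periodic open sets \cite{Taufer}, from periodic
measurable sets in the plane \cite{LBM}, from sets that are dense on shrinking
scales \cite{LBY}, and under the comb condition of Green--Kleinhenz \cite{GK}.
The last paper leaves the sufficiency of thickness as a question, even for
uniformly continuous observation functions. For smooth confining potentials of
at most quadratic growth, the closest result is due to Prouff \cite{Prouff}.
He shows that if all high-energy trajectories spend a definite time in a set,
then a sufficiently large neighborhood of that set is observable, and he proves
a converse with a similar enlargement. For power potentials,
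Theorem~\ref{thm-r} closes the gap between these two statements. On tori,
Burq--Zhu \cite{BZ} reduce observability from rough sets to uniform
integrability of free waves, and Jaye--Sethi \cite{JS} use fractional
regularity of a damping coefficient.

The main difficulty is that a solution can oscillate on the same small scales
as $E$. Both sufficiency results follow from Proposition~\ref{prop-main}, which
bounds the observation cost by $N^{o(1)}$ for data in a phase space region of
diameter $N$. Suppose that such a solution is polynomially small on $E$. We
transfer this smallness from the spatial scale $1/N$ up to the scale $1$, where
it contradicts \eqref{equ-tt}. Passing to a larger spatial scale means cutting
the frequencies into smaller pieces. Analyticity in time makes each piece
small, but costs a factor equal to the number of pieces. This factor is not
paid in directions along which $E$ is nearly invariant. On the other hand, once
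the velocities have spread in some direction, the averages of $\ind_E$ along
typical trajectories are nearly invariant in that direction. A volume argument
shows that new directions can appear only boundedly many times.

Several ingredients have well-known origins. Poisson integrals of logarithms
are the classical route to the Logvinenko--Sereda theorem \cite{LS}.
Lemma~\ref{lem-dec} iterates the decoupling theorem of Bourgain--Demeter
\cite{BD} in the manner of refined decoupling \cite{GIOW}. The alternative
between spreading and concentration near a subspace comes from Bourgain--Guth
\cite{BG}. Lemma~\ref{lem-flat} is a form of velocity averaging \cite{GLPS},
and adding up its gains over scales is modeled on local entropy averages
\cite{HS}. Low energies are removed by compactness and uniqueness \cite{BLR},
and necessity is proved with Gaussian packets, both as in \cite{Wang}.

\subsection{Declaration of AI Use}
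This manuscript, including its proofs, was produced by an AI system (Claude,
Anthropic). It has not been checked by a human referee.

\section{Preliminaries}
\subsection{Wave packets}
We mostly work with $U(t)=e^{-it(-\Delta+V)}$. For $m=0$ and $m=1$ it equals
$U_m(t)$ up to a phase. For $\rho=(x_0,\xi_0)$ put
$\tau_\rho g(x)=e^{ix\cdot\xi_0}g(x-x_0)$. Let
$\phi(x)=\pi^{-d/4}e^{-|x|^2/2}$ and $\phi_\rho=(2\pi)^{-d/2}\tau_\rho\phi$.
Then $f=\int\langle f,\phi_\rho\rangle\phi_\rho\,d\rho$, and
$\norm{\int c(\rho)\phi_\rho\,d\rho}_2\le\norm c_2$. The phase space density of
$g$ at spatial scale $r$ is
\[
F_r[g](x,\xi)=\pi^{-d/2}r^d\,\bigl|e^{-r^2|D-\xi|^2/2}g(x)\bigr|^2 .
\]
It satisfies $F_1[g](\rho)=|\langle g,\phi_\rho\rangle|^2$ and
\begin{equation}\label{equ-marg}
\int F_r[g]\,d\xi=|g|^2*\gamma_r,\qquad
\gamma_r(x)=(\pi r^2)^{-d/2}e^{-|x|^2/r^2}.
\end{equation}
We write $d\mu_g=F_1[g]\,d\rho$.

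If $u(t)=U(t)f$, then $\tau_{\rho(t)}^{-1}u(t)$, multiplied by a suitable phase
depending on $t$, is a function $u^\rho$ with
\begin{equation}\label{equ-frame}
i\partial_tu^\rho=(-\Delta+V_\rho)u^\rho,\qquad
V_\rho(t,y)=V(x_\rho+y)-V(x_\rho)-y\cdot\nabla V(x_\rho).
\end{equation}
We call $u^\rho$ the solution in the frame of $\rho$. For $S\ge1$ set
\[
|(y,\zeta)|_S=|y|+|\zeta|/S,\qquad
\norm g_{k,S}=\sum_{|\beta|+|\beta'|\le k}\norm{y^\beta(D/S)^{\beta'}g}_2 .
\]

\begin{lemma}\label{lem-wp}
For $|t|\le T/S$, the map $\rho\mapsto\rho(t)$ is bi-Lipschitz for $|\cdot|_S$,
and $\norm{u^\rho(t)}_{k,S}\le C_k\norm{u^\rho(0)}_{k,S}$. The constants do not
depend on $S$ or $\rho$.
\end{lemma}
\begin{proof}
The derivatives of $V$ of order at least two are bounded. Hence the Hamiltonian
vector field is $CS$-Lipschitz for $|\cdot|_S$. Also
$|\partial_y^\beta V_\rho|\le C_\beta\jp y$ for $|\beta|\ge1$. So for
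$|\beta|+|\beta'|\le k$, the commutator of $-\Delta+V_\rho$ with
$y^\beta(D/S)^{\beta'}$, applied to $g$, has norm at most $C_kS\norm g_{k,S}$.
Gronwall's inequality gives both claims.
\end{proof}

With $S=1$, the functions $\tau_{\rho(t)}^{-1}U(t)\phi_\rho$, $|t|\le T$, are
bounded in the Schwartz class. Integration by parts gives
\begin{equation}\label{equ-gab}
|\langle gU(t)\phi_\rho,U(t)\phi_{\rho'}\rangle|
\le C_k\norm g_{C^k}\jp{\rho-\rho'}^{-k}.
\end{equation}
The same argument and Schur's test give, for $\nu\in\R$ and $x_0\in\R^d$,
\begin{equation}\label{equ-schur}
\Bigl\|\jp{x-x_0}^\nu U(t)\int c(\rho)\phi_\rho\,d\rho\Bigr\|_2^2
\le C_\nu\int\jp{x_\rho(t)-x_0}^{2\nu}|c(\rho)|^2\,d\rho .
\end{equation}

\begin{lemma}\label{lem-far}
Let $0<m<1$. There is $\nu>0$ such that
\begin{gather}
\int_0^T\sup_y\jp y^{-4}|V_\rho(t,y)|\,dt\le C\jp\rho^{-\nu},\label{equ-far}\\
\sup_{0\le t\le T}\norm{(U_m(t)-U(t))f}_2^2\le C\int\jp\rho^{-\nu}\,d\mu_f .
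\label{equ-cmp}
\end{gather}
\end{lemma}
\begin{proof}
The energy $\Lambda=|\xi|^2+V(x)$ of $\rho$ is at least $\jp\rho^{2m}$, and we
may assume that it is large. The speed is at most $2\sqrt\Lambda$. Where
$\jp x\le\sqrt\Lambda/2$ we have
$\frac{d^2}{dt^2}|x|^2=8|\xi|^2-4x\cdot\nabla V\ge4\Lambda$. So the trajectory
visits $B(0,\Lambda^{1/4})$ boundedly many times during $[0,T]$, each time for
a duration $O(\Lambda^{-1/4})$. Therefore
\[
\int_0^T\jp{x_\rho(t)}^{2m-2}\,dt\le C\jp\rho^{-\nu}.
\]
This gives \eqref{equ-far}, because $|V_\rho|\le C\jp{x_\rho}^{2m-2}\jp y^4$.
Since $0\le V-|x|^{2m}\le C\jp x^{m-1}$, it also gives \eqref{equ-cmp}, by
Duhamel's formula and \eqref{equ-schur}.
\end{proof}

\subsection{A local integrability estimate}
Let $p=2+4/d$, and let $Q$ run over the unit lattice cubes. The next lemma
prevents the mass from concentrating on sets of polynomially small density.

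\begin{lemma}\label{lem-dec}
For $\varepsilon>0$ and $0<r\le1$,
\[
\int_0^T\!\!\int_{\R^d}\sum_Q\norm{F_r[U(t)f](\cdot,\xi)}_{L^{p/2}(Q)}\,d\xi\,dt
\le C_\varepsilon r^{-\varepsilon}\norm f_2^2 .
\]
\end{lemma}
\begin{proof}
Let $P_\sigma$ be a smooth frequency partition of unity adapted to cubes
$\sigma$ of side $S$, and put
$\norm g_{X_S}^2=\sum_{\sigma,Q}\norm{P_\sigma g}_{L^p(Q)}^2$. Convolution with
an $L^1$ kernel is bounded on $\ell^2_QL^p(Q)$. Hence the $\xi$-integral in the
lemma is at most $C\norm{U(t)f}_{X_{1/r}}^2$.

We use the following theorem \cite[Theorem~1.1]{BD}. If $G$ has spectrum in the
$S^{-1}$-neighborhood of a bounded piece of the paraboloid in $\R^{d+1}$, and
$G_\tau$ are its parts over cubes of side $S^{-1/2}$, then
$\norm G_p^2\le C_\varepsilon S^\varepsilon\sum_\tau\norm{G_\tau}_p^2$.
Let $g$ have spectrum in a cube of side $CS$. Rescale, and multiply
$e^{it\Delta}g$ by a band-limited Schwartz function of $St$. This gives
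\begin{equation}\label{equ-bd}
S\int_0^{1/S}\norm{e^{it\Delta}g}_p^2\,dt
\le C_\varepsilon S^\varepsilon\sum_\tau\norm{P_\tau g}_p^2 ,
\end{equation}
where $\tau$ now has side $\sqrt S$. Here we used
$\norm{e^{it\Delta}P_\tau g}_p\le C(1+S|t|)^{d}\norm{P_\tau g}_p$.

Take a band-limited Schwartz function $\psi$ with
$\sum_{j\in\Z^d}\psi(\cdot-j)=1$. For $g\in L^2$ put
$g_{j\sigma}=\psi(\cdot-j)P_\sigma g$, and let $\rho_{j\sigma}$ consist of $j$
and the center of $\sigma$. Then
$\sum\norm{\tau_{\rho_{j\sigma}}^{-1}g_{j\sigma}}_{k,S}^2\le C_k\norm g_2^2$.
Let $0\le t\le1/S$. By Lemma~\ref{lem-wp}, the points $\rho_{j\sigma}(t)$ are
uniformly separated for $|\cdot|_S$. Also, $U(t)g_{j\sigma}$ is concentrated
within distance $S^\varepsilon$ of $\rho_{j\sigma}(t)$, with rapidly decreasing
tails. By Cauchy--Schwarz,
\[
\norm{U(t)g}_{X_S}^2\le CS^{C\varepsilon}\sum_{j,\sigma}\sup_{\sigma'}
\norm{P_{\sigma'}U(t)g_{j\sigma}}_p^2+C\norm g_2^2 .
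\]
In the frame of $\rho_{j\sigma}$, the function $U(t)g_{j\sigma}$ differs from
the free solution by at most
$CS^{-1}\norm{\tau_{\rho_{j\sigma}}^{-1}g_{j\sigma}}_{2,S}$ in $L^2$. The norm of
$P_{\sigma'}$ from $L^2$ to $L^p$ is at most $CS^{d/(d+2)}\le CS$. So we may
replace the supremum by $\norm{e^{it\Delta}g_{j\sigma}}_p^2$, and
\eqref{equ-bd} yields
\[
S\int_0^{1/S}\norm{U(t)g}_{X_S}^2\,dt
\le CS^{C\varepsilon}\bigl(\norm g_{X_{\sqrt S}}^2+\norm g_2^2\bigr).
\]
Take $g=U(t_0)f$ and integrate over $|t_0|\le1$. The best constant $A(S)$ in
$\int_0^1\norm{U(t)f}_{X_S}^2dt\le A(S)\norm f_2^2$ thus satisfies
$A(S)\le C_\varepsilon S^\varepsilon(A(\sqrt S)+1)$ for every $\varepsilon$. It
is bounded for $S\le4$. After $O(\log\log S)$ iterations we get
$A(S)\le C_\varepsilon S^{3\varepsilon}$.
\end{proof}

\section{A subpolynomial bound for measurable observation}
The constants $T,R,\gamma,\kappa,\delta>0$ are fixed in this section, and $T$
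is an integer.

\begin{proposition}\label{prop-main}
Let $0\le m<1$. The following holds for all sufficiently large $N$. Let
$\Omega\subset\R^{2d}$ be a measurable set of diameter at most $N$ with
\begin{equation}\label{equ-h1}
\int_0^T\sup_y\jp y^{-4}|V_\rho(t,y)|\,dt\le N^{-\kappa}\qquad(\rho\in\Omega).
\end{equation}
Let $\norm f_2=1$ and $\mu_f(\Omega^c)\le N^{-\delta}$. If
$h:[0,T]\times\R^d\to[0,1]$ is measurable and
\begin{equation}\label{equ-h2}
\int\!\!\int_0^T\!\!\int_{|y|\le R}h(t,x_\rho(t)+y)\,dy\,dt\,d\mu_f(\rho)\ge\gamma,
\end{equation}
then $\int_0^T\!\int h\,|U(t)f|^2\,dx\,dt\ge N^{-\delta}$.
\end{proposition}

\subsection{Conventions and a tree of trajectories}
Suppose that the proposition fails along a sequence $N\to\infty$. Extend $h$ by
zero to all times. Let $c$ be the $L^2$-normalized restriction of
$\langle f,\phi_\rho\rangle$ to $\Omega$, and put
\[
d\mu=|c|^2d\rho,\qquad u(t)=U(t)\int c(\rho)\phi_\rho\,d\rho,\qquad
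h^\rho(t,y)=h(t,x_\rho(t)+y).
\]
We halve $\kappa$ and $\delta$. Then we may enlarge $N$ by a bounded factor, and
\begin{equation}\label{equ-small}
\iint h|u|^2\,dx\,dt\le N^{-\delta}.
\end{equation}

The proof uses finitely many rational numbers in $(0,1]$, chosen in
Section~\ref{sec-sum} independently of $N$. They are weights $\lambda$,
strengths $\varsigma$, thresholds $\theta$ forming a set $\Theta$, and the
numbers $b_j=(3/4)^j$ up to some index. Every weight satisfies
$\lambda\le c_0\min\{\kappa,\delta\}$, where $c_0=c_0(d)$ is a small rational
number. We next choose $\eta$, much smaller than all these numbers and dividing
each of them. Finally we choose $\alpha$ dividing $\eta$, with
$|\Theta|\alpha/\eta$ much smaller than $\eta$. We may assume that
$N^{\alpha/8}$ is a power of two, and we put $K=N^\eta$. Constants $C$ may
depend on all these choices, while $C_d$ depends only on $d$.

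We also use a parameter $L=N^{o(1)}$ with $L\ge\log N$. An error that is
$O_k(N^CL^{-k})$ for all $k$ is called negligible. We let $\log_NL$ tend to
zero so slowly that negligible errors are smaller than every power of $1/N$.

The expectation $\E$ refers to the probability measure $T^{-1}dt\,d\mu(\rho)$
on $[0,T]\times\Omega$. A statement holds \emph{typically} if it fails with
probability $o(1)$.

The \emph{levels} are the numbers $a=0,\eta,2\eta,\dots,1$. An $a$-interval is
a dyadic time interval of length $N^{-a}$. On each $a$-interval we partition
$\Omega$, up to a $\mu$-null set, into \emph{atoms} $\A$ of positive mass. In
each atom we choose a representative, and we write $x_\A$, $\xi_\A$, $u^\A$,
$h^\A$ for the associated objects. At level $0$ the atoms are cut out by the
unit lattice cubes. On an $a$-interval with $a>0$, we merge those atoms of level
$a-\eta$ whose representatives lie, at the left endpoint of the interval, in
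the same cell of the grid with side $1$ in $x$ and side $N^a$ in $\xi$. The
merged atoms are the \emph{children} of the new atom.

By induction and Lemma~\ref{lem-wp}, there is $C_0$ such that, on the
$a$-interval,
\begin{equation}\label{equ-atom}
|\rho(t)-\rho'(t)|_{N^a}\le C_0\qquad(\rho,\rho'\in\A).
\end{equation}
Moreover, at each time a unit ball for $|\cdot|_{N^a}$ meets $O(1)$ atoms of
level $a$. An atom therefore has $O(K^d)$ children. A pair $(t,\rho)$
determines one atom at each level, and these atoms are nested. We often
combine Markov's inequality with the identity
\begin{equation}\label{equ-mk}
\E\frac{q(t,\A)}{\mu(\A)}=\frac1T\int_0^T\sum_\A q(t,\A)\,dt .
\end{equation}

\begin{lemma}\label{lem-model}
For a typical atom $\A$ of level $a$ there is a solution $v$ of
$i\partial_tv=-\Delta v$, with Schwartz data and $\norm v_2\le N^{o(1)}$, such
that
\[
\iint_{|(y,\zeta)|_{N^a}\le L^5}F_r\bigl[\mu(\A)^{-1/2}u^\A(t)-v(t)\bigr]\,dy\,d\zeta
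\le N^{-\kappa}
\]
for all $t$ in its $a$-interval and $N^{-a}\le r\le1$. If $a=1$, the same bound
holds for the squared $L^2(|y|\le L^5)$ norm of the difference.
\end{lemma}
\begin{proof}
Let $\A^*$ be the set of trajectories within $|\cdot|_{N^a}$-distance $L^6$ of
the representative at the left endpoint. These sets have overlap $L^C$, and
there are $O(N^{2d})$ atoms. By \eqref{equ-mk}, typically
$\mu(\A^*)\le N^{o(1)}\mu(\A)$ and $\mu(\A)\ge N^{-3d}$. By
Lemma~\ref{lem-wp}, the wave packets outside $\A^*$ contribute negligibly in
the region considered. For $a=1$ they are far away in $y$, since $\Omega$ has
diameter at most $N$. Take the part of $\mu(\A)^{-1/2}u^\A$ that comes from
$\A^*$, and let $v$ be the free solution with the same value at the left
endpoint. By Duhamel's formula for \eqref{equ-frame}, \eqref{equ-h1} and
\eqref{equ-schur}, the two differ by at most $N^{-\kappa+o(1)}$ in $L^2$.
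\end{proof}

\subsection{A Poisson inequality for free waves}
Let $P_\tau(s)=\pi^{-1}\tau/(\tau^2+s^2)$. Let $\mathsf s$ be a random variable
with density $P_{1/2}$, and let $(\mathsf y,\mathsf z)$ be independent of it and
uniform in the ball of radius $R+1$ in $\R^{2d}$. We write $\mathbf E$ for
averages in these variables. The density $k$ of
$(\mathsf s,\mathsf y+2\mathsf s\mathsf z)$ is bounded below on
$[0,T]\times B(0,R)$. For a bounded real function $g(t,y)$ put
\[
w_r[g](t,y,\zeta)=\iint k(s,y')\,g(t+r^2s,\;y+2r^2s\zeta+ry')\,ds\,dy' .
\]
This is an average of $g$ over a tube of width $r$, duration $r^2$ and velocity
$2\zeta$.

Since translations are continuous in $L^1$, each of the following operations
changes $w_r[g]$ by $o(1)$, uniformly for $|g|\le C$:
\begin{itemize}[nosep]
\item moving $\zeta$ by $o(1/r)$;
\item translating $g(t',\cdot)$ by a vector of size $o(r)$ that may depend on $t'$;
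\item modifying $g$ at the times $t'$ with $|t'-t|>Lr^2$.
\end{itemize}
For the same reason, if $r=o(r')$ and $\zeta'=\zeta+\mathsf z/r'$, then
\begin{equation}\label{equ-semi}
w_{r'}(t,y,\zeta)=\int P_{(r'^2-r^2)/2}(s)\,
\mathbf E\,w_r(t+s,\;y+r'\mathsf y+2s\zeta',\;\zeta')\,ds+o(1).
\end{equation}

The densities $F_r$ obey two matching inequalities. The first comes from
\[
e^{-r^2|D-\zeta|^2/2}g(y)=e^{-r^2|\zeta|^2/2}(e^{r^2\Delta/2}g)(y-ir^2\zeta).
\]
Thus $\log F_r+r^2|\zeta|^2$ is subharmonic in $(y/r,r\zeta)$, and
\begin{equation}\label{equ-sub}
\log F_r(y,\zeta)\le C+\mathbf E\log F_r(y+\varrho r\mathsf y,\;\zeta+\varrho\mathsf z/r)
\qquad(0<\varrho\le1).
\end{equation}
Next let $v$ be a free solution with Schwartz data. The function
$z\mapsto[e^{-(r^2/2+z)|D-\zeta|^2}v(t)](y)$ is bounded and holomorphic in the
right half-plane. At $z=is$ it has the same modulus as
$[e^{-r^2|D-\zeta|^2/2}v(t+s)](y+2s\zeta)$. Hence, for $r<r'$,
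\begin{equation}\label{equ-poi}
\log F_{r'}[v(t)](y,\zeta)\le d\log\frac{r'}r+
\int P_{(r'^2-r^2)/2}(s)\log F_r[v(t+s)](y+2s\zeta,\zeta)\,ds .
\end{equation}

For $\Xi\subset\R^d$ define
\begin{equation}\label{equ-M}
\M_r(t;Y)=1+\int_{|y|\le Y}\int_{\dist(\zeta,\Xi)\le1/r}
F_r[v(t)]\,N^{\lambda w_r[g]}\,d\zeta\,dy ,
\end{equation}
and $\M_0(t;Y)=1+\int_{|y|\le Y}|v|^2N^{\lambda g}\,dy$. We write $\pi_W$ for the
orthogonal projection on a subspace $W$. Fix a smooth even function $\varphi$
equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\begin{lemma}\label{lem-step}
Let $\norm v_2\le N$, $|g|\le C$, $r\ge1/N$ and $L^3r\le r'\le1$. Let
$\Xi\subset B(0,L/r'^2)$, and let $W$ be a subspace such that
\begin{gather}
|\zeta-\zeta'|\le2|\pi_W(\zeta-\zeta')|+L/r'\qquad(\zeta,\zeta'\in\Xi),\label{equ-graph}\\
g(t,y+y')-g(t,y)=o(1)\quad\text{uniformly for }y'\in W,\ |y'|\le r'.\label{equ-inv}
\end{gather}
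Then
\[
\log_N\M_{r'}(t;Y)\le\int P_{r'^2/2}(s)\log_N\M_r(t+s;Y+L^3)\,ds+o(1).
\]
The same holds for $r=0$, $r'=1/N$ and $W=\{0\}$.
\end{lemma}
\begin{proof}
Let $(\zeta_j)$ be a maximal $1/r'$-separated subset of the $1/r'$-neighborhood
of $\Xi$. Put $B_j=B(\zeta_j,1/r')$ and
$v_j=\varphi(r'|\pi_W(D-\zeta_j)|/L)v$. For $\zeta\in B_j$ we have
$F_{r'}[v]\le2F_{r'}[v_j]$, up to an error with negligible integral.

Apply to $v_j$, in turn, \eqref{equ-sub} at scale $r'$ with $\varrho=1$, then
\eqref{equ-poi}, then \eqref{equ-sub} at scale $r$ with $\varrho=1/L$. Add
$\lambda\log N$ times \eqref{equ-semi}. The third averaging changes $w_r$ by
$o(1)$. With $Q_j=F_r[v_j]N^{\lambda w_r}$, Jensen's inequality gives
\[
F_{r'}[v_j]N^{\lambda w_{r'}}(t,y,\zeta)\le N^{o(1)}\exp\int P_{(r'^2-r^2)/2}(s)
\log\bigl[(r'/r)^d\,\mathbf E\,Q_j(t+s,y^*,\zeta^*)\bigr]ds .
\]
Here, for an independent copy $(\mathsf y',\mathsf z')$ of $(\mathsf y,\mathsf z)$,
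\[
y^*=y+r'\mathsf y+2s(\zeta+\mathsf z/r')+r\mathsf y'/L,\qquad
\zeta^*=\zeta+\mathsf z/r'+\mathsf z'/(Lr).
\]
Integrate over $|y|\le Y$ and $\zeta\in B_j$, and sum over $j$. By H\"older's
inequality, these operations can be moved under the logarithm. The quantity
under the logarithm is then at most $N^C$, so the times $|s|>Lr'^2$ contribute
a factor $N^{o(1)}$. For the other times $|y^*-y|\le CL^2$. The density of
$\zeta^*$ is at most $C(Lr)^d$, and $|B_j|\le Cr'^{-d}$. So this quantity is at
most
\[
CL^d\int_{|y|\le Y+CL^2}\int_{\dist(\zeta,\Xi)\le1/r}
\sum_jF_r[v_j(t+s)]\,N^{\lambda w_r}\,d\zeta\,dy .
\]

By \eqref{equ-graph}, a ball of radius $L/r'$ in $W$ contains $\pi_W\zeta_j$ for
at most $L^C$ indices $j$. The multipliers defining the $v_j$ are convolutions
along $W$ with modulates of one Schwartz function at scale $r'/L$. Bessel's
inequality on $W$ therefore gives, for every $n$,
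\[
\sum_jF_r[v_j](y,\zeta)\le C_nL^C\int_W(L/r')^{\dim W}\jp{Ly'/r'}^{-n}
F_r[v](y-y',\zeta)\,dy' .
\]
The part $|y'|>r'$ is negligible. On the rest, $w_r$ is invariant up to $o(1)$
by \eqref{equ-inv}. The quantity under the logarithm is thus at most
$N^{o(1)}\M_r(t+s;Y+L^3)$. Since $0\le\log_N\M_r\le C$, we may replace the
kernel by $P_{r'^2/2}$, and the claim follows.

For $r=0$, omit the third averaging and replace $r^{-d}F_r[v]$ by
$\pi^{-d/2}|v|^2$ in \eqref{equ-poi}. There are only $L^C$ balls $B_j$ in this
case.
\end{proof}

\subsection{Spreading of velocities and averages along trajectories}
We call the passage from level $a$ to level $a-\eta$ the \emph{window} $a$. For
a child $\A'$ of $\A$, let $\zeta_{\A'}=\xi_{\A'}-\xi_\A$, evaluated at the left
endpoint of the $a$-interval. A \emph{slab} with unit normal $\omega$ is a set
$\{\zeta:|\omega\cdot\zeta-\beta|\le N^{a-\eta}\}$. Fix a family $\mathcal W$ of
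$O(N^{d^2\alpha})$ subspaces whose projections are $\frac14N^{-\alpha}$-dense
among all orthogonal projections.

\begin{lemma}\label{lem-class}
Let $\theta\in\Theta$. The children of an atom $\A$ of level $a$ can be divided
into at most $K^{(d+1)\theta}$ classes, each carrying a subspace
$W\in\mathcal W$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Two velocities in one class satisfy
$|\zeta-\zeta'|\le2|\pi_W(\zeta-\zeta')|+2N^{a-\eta}$.
\item In any slab with normal $\omega$, the children whose subspace satisfies
$|\pi_W\omega|\ge\frac12N^{-\alpha}$ have total mass at most $dK^{-\theta}\mu(\A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct sets of children, called pieces. A piece of depth $n$ lies in $n$
slabs, and $W_0$ denotes the orthogonal complement of their normals. The piece
of depth $0$ consists of all children.

Let $\mathcal S$ be a piece of depth $n<d$. Suppose that a slab whose normal
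satisfies $|\pi_{W_0}\omega|\ge\frac14N^{-\alpha}$ contains remaining children
of $\mathcal S$ of mass at least $K^{-\theta}\mu(\mathcal S)$. Remove them and
declare them a piece of depth $n+1$. This stops after at most $K^\theta$
removals. The remainder is a preliminary class, and so is each piece of depth
$d$. To each preliminary class attach $W\in\mathcal W$ approximating its $W_0$.
Pieces of equal depth are disjoint, which proves (ii).

There are at most $(d+1)K^{d\theta}$ preliminary classes. On each of them,
$\pi_{W_0^\perp}\zeta$ ranges over a set of diameter $CN^{d\alpha}N^{a-\eta}$.
Split this set into $O(N^{d^2\alpha})$ parts of diameter $N^{a-\eta}$. This
gives (i) and the bound on the number of classes.
\end{proof}

Let $W_{a,\theta}(t,\rho)$ be the subspace attached in this way to $(t,\rho)$.
It is constant on $a$-intervals and on atoms of level $a-\eta$. The
\emph{history} of $(t,\rho)$ at level $b$ is the list
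$(W_{a,\theta})_{a>b,\,\theta\in\Theta}$. There are at most
$CN^{d^2|\Theta|\alpha/\eta}$ possible histories. The \emph{gain} of a history
in a unit direction $\omega$ is
\[
G(\omega)=\eta\sum_{a>b}\max\{\theta:|\pi_{W_{a,\theta}}\omega|>N^{-\alpha}\},
\qquad\max\varnothing=0 .
\]
A history \emph{$\varsigma$-covers} $W$ if $G(\omega)\ge\varsigma$ whenever
$|\pi_W\omega|\ge N^{-\alpha/4}$.

From now on $r$ is an integer power of $N^{\alpha/8}$. Given $W\in\mathcal W$ and
$r'=N^{\alpha/8}r$, put
\begin{equation}\label{equ-split}
h_\flat=\varphi(Lr'|\pi_WD|)h,\qquad h_\sharp=\varphi(r|D|/L)(h-h_\flat).
\end{equation}
Both are real and bounded by $C_d$, and $h_\flat$ satisfies \eqref{equ-inv}. The
next lemma shows that $h_\sharp$ averages out along trajectories whose history
covers $W$.

\begin{lemma}\label{lem-flat}
Let $b$ be a level and $N^{-b}\le r\le K^{-2}$. Let $J$ be the dyadic interval
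of length $rN^{-b-\alpha}$ containing $t$, and let $\A$ be the atom of level $b$
of $(t,\rho)$. Typically the following holds for all $\rho'\in\A$, all
$W\in\mathcal W$, and all sets $\mathcal H$ of histories at level $b$ that
$\varsigma$-cover $W$:
\[
\frac1{|J|}\int_J\ind\{\text{the history of }(s,\rho')\text{ is in }\mathcal H\}\,
h_\sharp^{\rho'}(s,y)\,ds=o(1),
\]
uniformly for $|y|\le L^5$ outside a set of measure $N^{-\varsigma/2}$.
\end{lemma}
\begin{proof}
\leavevmode
\step{Step 1. A recursion for the averages.}
Fix $W$ and one history. For $a\ge b$ put $\ell_a=rN^{-a-\alpha}$. We define a
function $X_a(J,\A)$ of $y$ for each dyadic interval $J$ of length $\ell_a$ and
each atom $\A$ of level $a$. Let $X_1=|J|^{-1}\int_Jh_\sharp^\A\,ds$.

An interval $J$ of length $\ell_{a-\eta}=K\ell_a\le N^{-a}$ consists of
consecutive intervals $J_0,\dots,J_{K-1}$ of length $\ell_a$. Let $\A'$ be a
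child of $\A$, and let $y_0=O(1)$ be the value of $x_{\A'}-x_\A$ at the left
endpoint of $J$. If the subspaces of $\A'$ in window $a$ are those of the fixed
history, set
\begin{equation}\label{equ-rec}
X_{a-\eta}(J,\A')(y)=\frac1K\sum_{n=0}^{K-1}
X_a(J_n,\A)(y+y_0+2n\ell_a\zeta_{\A'}).
\end{equation}
Otherwise set $X_{a-\eta}(J,\A')=0$.

On $J_n$ we have $x_{\A'}-x_\A=y_0+2n\ell_a\zeta_{\A'}+O(rN^{-\alpha})$, by
\eqref{equ-atom} and the boundedness of $\nabla^2V$. Also
$|\nabla h_\sharp|\le CL/r$. Let $\ind_a(s)$ indicate that the history of $\A$ at
level $a$ and time $s$ agrees with the fixed one. By induction,
\[
\Bigl|X_a(J,\A)-\frac1{|J|}\int_J\ind_a\,h_\sharp^\A\,ds\Bigr|
\le\frac{CLN^{-\alpha}}{|J|}\int_J\ind_a\,ds .
\]
The same bound holds with any $\rho'\in\A$ in place of the representative,
after translating $X_a$ by $O(1)$. Different histories occupy disjoint sets of
times, so the errors add up to $o(1)$.

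Choose $\psi\asymp\jp y^{-d}$ with $|\nabla\psi|\le C\psi$ and spectrum in the
unit ball. For example, convolve $\jp y^{-d}$ with a nonnegative band-limited
Schwartz function. Let $X$ be the sum of $|X_b|$ over all $W$ and all histories
that $\varsigma$-cover $W$. It suffices to show that
\begin{equation}\label{equ-X}
\E\norm{\psi X}_2^2\le N^{-3\varsigma/4}.
\end{equation}
Indeed, typically $X\le1/L$ on $B(0,2L^5)$ outside a set of measure
$N^{-\varsigma/2}$, by Markov's inequality.

\step{Step 2. The gain in one window.}
The spatial spectrum of $h_\sharp$ lies in
$\{|\xi|\le2L/r,\ |\pi_W\xi|\ge1/(Lr')\}$. Split $h_\sharp$ into $N^{C_d\alpha}$
bounded functions with spectra in balls of radius $N^{-2\alpha}/r$. The
recursion is linear, so we treat one of them. There is a unit vector $\omega$
with $|\pi_W\omega|\ge N^{-\alpha/4}$ such that every frequency $\xi$ of every
$\psi X_a$ satisfies
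\[
N^{-\alpha}\le r|\xi|\le3L,\qquad\bigl|\xi/|\xi|-\omega\bigr|\le\tfrac12N^{-\alpha}.
\]
Put $g_n=\psi X_a(J_n,\A)$. The shifts $2n\ell_a\zeta_{\A'}$ are $O(Kr)=O(1/K)$.
Moving $\psi$ through \eqref{equ-rec} and using Plancherel's theorem, we get
\begin{equation}\label{equ-pl}
\norm{\psi X_{a-\eta}(J,\A')}_2^2\le
C\int\Bigl|\frac1K\sum_n\widehat g_n(\xi)e^{2in\ell_a\xi\cdot\zeta_{\A'}}\Bigr|^2d\xi
+\frac C{K^3}\sum_n\norm{g_n}_2^2 .
\end{equation}
We use the large sieve \cite{Mont} in the following form. For a positive
measure $\nu$ on $[-1,1]$,
\[
\int\Bigl|\frac1K\sum_{n=0}^{K-1}c_ne^{in\vartheta}\Bigr|^2d\nu(\vartheta)
\le C\sup_{\vartheta}\nu([\vartheta,\vartheta+1/K])\,\frac1K\sum_n|c_n|^2 .
\]
For fixed $\xi$, let $\nu$ have mass $\mu(\A')$ at $2\ell_a\xi\cdot\zeta_{\A'}$
for each child whose subspaces agree with the history. These points are
$O(LN^{-\alpha})$. An interval of length $1/K$ corresponds to at most
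$N^{2\alpha}$ slabs with normal $\xi/|\xi|$. Let $\theta_a$ be the maximum in the
term $a$ of $G(\omega)$. By Lemma~\ref{lem-class}(ii), or trivially if
$\theta_a=0$, the supremum is at most $dN^{2\alpha}K^{-\theta_a}\mu(\A)$. Summing
\eqref{equ-pl} therefore gives
\[
\E\norm{\psi X_{a-\eta}}_2^2\le CN^{2\alpha}K^{-\theta_a}\,\E\norm{\psi X_a}_2^2 .
\]
Since $X_1$ is bounded and $G(\omega)\ge\varsigma$, we obtain
$\E\norm{\psi X_b}_2^2\le CN^{2\alpha/\eta-\varsigma}$. The sums over frequency
balls, subspaces and histories cost $CN^{C_d|\Theta|\alpha/\eta}$. This proves
\eqref{equ-X}.
\end{proof}

\subsection{Passing through one window}
Let $\chi$ be a measurable function of time with values in $\{0,1\}$, and let
$\A$ be the atom of level $a$ of $(t,\rho)$. With $r=N^{-a}$, define
\begin{equation}\label{equ-Z}
Z_a(\lambda,\chi)=\log_N\Bigl(1+\frac1{\mu(\A)}
\int_{|y|\le(1+a)L^4}\int_{|\zeta|\le(C_0+2)N^a}
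F_r[u^\A(t)]\,N^{\lambda w_r[\chi h^\A]}\,d\zeta\,dy\Bigr).
\end{equation}
If $Z_a/\lambda$ is small, the solution is polynomially small at scale $r$
wherever the tube average of $\chi h$ is substantial. We shall propagate this
property from $a=1$ to small $a$.

The function $Z_a$ is increasing in $\chi$. By \eqref{equ-mk} and Jensen's
inequality, $\E Z_a(0)=o(1)$. We also have, using H\"older's inequality,
\begin{equation}\label{equ-low}
0\le Z_a(\lambda)\le\lambda+Z_a(0),\qquad
\frac{Z_a(\lambda')}{\lambda'}\le\frac{Z_a(\lambda)}\lambda+\frac{Z_a(0)}{\lambda'}
\quad(\lambda'\le\lambda).
\end{equation}
So events of probability $o(1)$ do not affect $\E Z_a$, and the weight may be
lowered at no cost.

The starting point is
\begin{equation}\label{equ-start}
\E Z_1(\lambda,1)=o(1).
\end{equation}
To prove it, note that $N^{\lambda h}\le1+N^\lambda h$. By \eqref{equ-small} and
\eqref{equ-mk}, typically
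$\int_{|y|\le L^5}|u^\A|^2N^{\lambda h^\A}\,dy\le N^{o(1)}\mu(\A)$. Now apply
Lemma~\ref{lem-model}, and Lemma~\ref{lem-step} with $r=0$ and
$\Xi=B(0,(C_0+2)N)$. Then average over the $1$-interval, which is much longer
than $N^{-2}$.

The windows $a\in(b_{j+1},b_j]$ form \emph{stage} $j$. During this stage, $I$ is
the $b_j$-interval containing $t$, and $\overline Z_a$ is the average of $Z_a$
over $I$ with $\rho$ fixed. All atoms and subspaces of the stage are constant on
$I$. All durations $r^2$ in the stage are at most $|I|^{3/2}$, so the values of
$\chi$ outside $I$ affect $\overline Z_a$ only by $o(1)$.

\begin{proposition}\label{prop-win}
Let $a$ be a window of stage $j$. Suppose that $\chi$ is prescribed on each $I$
as a function of the atom of level $b_j$. Then typically the following hold.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\overline Z_{a-\eta}(\lambda,\chi)\le\overline Z_a(\lambda,\chi)+d\eta+o(1)$.
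\item Let $\lambda\le c_0\varsigma$, and let $b\ge a$ be a level. Suppose that, on
the intersection of $I$ with each $b$-interval, $\chi$ is the indicator of a set
of histories of $\rho$ at level $b$, all of which $\varsigma$-cover
$W_{a,\theta}$. Then
\[
\overline Z_{a-\eta}(\lambda,\chi)\le\overline Z_a(\lambda,\chi)+(d+1)\theta\eta+o(1).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\A$ be the atom of level $a$, and let $v$ be given by
Lemma~\ref{lem-model}. For (ii) use the classes of Lemma~\ref{lem-class}. For
(i) let each child be a class, with $W=\{0\}$. Let $\Xi$ be the union of the
balls $B(\zeta_{\A'},(C_0+3)N^{a-\eta})$ over the class of $\rho$. It satisfies
\eqref{equ-graph} for every $r'\le N^{\eta-a}$.

Define $\M_r$ by \eqref{equ-M} with $g=\chi h^\A$. Let $r$ run from $N^{-a}$ to
$N^{\eta-a}$ in steps $r'=N^{\alpha/8}r$. Let $Y$ start at $(1+a)L^4$ and decrease
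by $L^3$ at each step. By Lemma~\ref{lem-model} and $\lambda\le c_0\kappa$,
replacing $v$ by $\mu(\A)^{-1/2}u^\A$ changes $\M_r$ by a bounded factor. In
particular,
\begin{equation}\label{equ-in}
\log_N\M_{N^{-a}}\le Z_a+o(1).
\end{equation}

\step{Step 1. Replacement of $h$ by $h_\flat$.}
Fix a step $r,r'$ in case (ii). Let $w$ be $w_r$ or $w_{r'}$, evaluated in the
region of integration of \eqref{equ-M}. Mollification at scale $r/L$ changes $w$
by $o(1)$. Hence
\[
w[\chi h^\A]-w[\chi h_\flat^\A]=w[\chi h_\sharp^\A]+o(1).
\]
The intervals $J$ of Lemma~\ref{lem-flat} satisfy $|J|\le N^{-\alpha}r^2$ and
$|J||\zeta|\le CN^{-\alpha}r$. So we may replace $\chi h_\sharp^\A$ by its time
averages over these intervals, again with error $o(1)$.

Typically the conclusion of Lemma~\ref{lem-flat} holds for all but a fraction
$o(1)$ of the intervals $J\subset I$. For all but a fraction $o(1)$ of the times
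$t\in I$, the other intervals and the complement of $I$ have weight $o(1)$ in
$w$. Fix such a $t$ and any $\zeta$. By Fubini's theorem and Markov's
inequality, $w[\chi h_\sharp^\A]=o(1)$ outside a set of $y$ of measure
$LN^{-\varsigma/2}$.

By Lemma~\ref{lem-dec} and \eqref{equ-mk}, typically
\[
\int_{|\zeta|\le(C_0+2)N^a}\norm{F_r[u^\A(t)](\cdot,\zeta)}_{L^{p/2}(|y|\le L^5)}\,d\zeta
\le N^{o(1)}\mu(\A),
\]
and likewise for $r'$. By H\"older's inequality and Lemma~\ref{lem-model}, the
mass of $F_r[v]$ or $F_{r'}[v]$ on the exceptional set is at most
$N^{-\varsigma/(d+2)+o(1)}+2N^{-\kappa}$. The factors $N^{\lambda w}$ are at most
$N^{C_d\lambda}$. If $c_0$ is small, the exceptional set thus contributes less
than $1$. So replacing $h$ by $h_\flat$ changes $\log_N\M_r$ and $\log_N\M_{r'}$
by $o(1)$, for all but a fraction $o(1)$ of the times in $I$.

\step{Step 2. Passage to the children.}
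Apply Lemma~\ref{lem-step} at each step. In case (ii) take $g=\chi h_\flat^\A$
and use Step~1. In case (i), condition \eqref{equ-inv} is empty. We have
$0\le\log_N\M_r\le C$ at all times, $r'^2\le|I|^{3/2}$, and the number of steps
is bounded. Averaging over $I$ and using \eqref{equ-in}, we find for the last
quantity $\M=\M_{N^{\eta-a}}$ that
\begin{equation}\label{equ-out}
\frac1{|I|}\int_I\log_N\M\,dt\le\overline Z_a+o(1).
\end{equation}

Let $r=N^{\eta-a}$. For $|t'-t|\le Lr^2$, the frame of a child differs from that
of $\A$ by a Galilean motion, up to an error $O(L^2r^4)=o(r)$. So the two frames
give the same $w_r$ up to $o(1)$. The regions \eqref{equ-Z} of the children in
the class lie in the region of $\M$, and they have overlap $L^C$. Hence
\[
\sum_{\A'\text{ in the class}}\mu(\A')N^{Z_{a-\eta}}\le N^{o(1)}\mu(\A)\,\M .
\]
If there are at most $n$ classes, the mean of $N^{Z_{a-\eta}}/\M$ over $\A$ is
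therefore at most $N^{o(1)}n$. So typically
$Z_{a-\eta}\le\log_N\M+\log_Nn+o(1)$. Average over $I$, using \eqref{equ-low} at
the exceptional times, and apply \eqref{equ-out}. We can take $n=CK^d$ in case
(i) and $n=K^{(d+1)\theta}$ in case (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop-main}}\label{sec-sum}
Fix a small rational $\epsilon>0$, depending only on $d,T,R,\gamma$.

\step{Step 1. New directions appear at most $2d$ times.}
Let $\Gamma\subset\mathbb S^{d-1}$ be compact. It will contain the directions in
which no gain is yet known. Call a window $a$ \emph{$\theta$-active} for
$\Gamma$ if $|\pi_{W_{a,\theta}}\omega|>N^{-\alpha/2}$ for some $\omega\in\Gamma$.
Suppose that a history has gain at least $\varsigma$ outside $\Gamma$. Then it
$\varsigma$-covers every $W$ with $|\pi_W\omega|\le dN^{-\alpha/2}$ on $\Gamma$.
In particular it $\varsigma$-covers $W_{a,\theta}$ if $a$ is not $\theta$-active.

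Given a set $\mathcal L$ of at least $\theta/\eta$ windows that are
$\theta$-active for $\Gamma$, define the \emph{reduction}
\[
\Gamma'=\bigl\{\omega\in\Gamma:|\pi_{W_{a,\theta}}\omega|>N^{-\alpha}
\text{ for at most }|\mathcal L|/(2d)\text{ windows }a\in\mathcal L\bigr\}.
\]
This set is compact. Each direction in $\Gamma\setminus\Gamma'$ gains at least
$\theta^2/(2d)$ from the windows in $\mathcal L$. We claim that at most $2d$
successive reductions are possible.

We use the fact that a compact set in $\R^d$ contains at most $d$ vectors of
which all its elements are linear combinations with coefficients in $[-1,1]$.
Indeed, take a basis of its span, chosen from the set, of maximal volume.

Put $\mathcal K=\conv(\pm\Gamma\cup B(0,N^{-\alpha}))$, and define
$\mathcal K'\subset\mathcal K$ in the same way from $\Gamma'$. Apply the fact to
$\Gamma'$. For some $a\in\mathcal L$, all the chosen vectors have projection at
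most $N^{-\alpha}$ on $W_{a,\theta}$. Since $a$ is active, there is a unit vector
$e\in W_{a,\theta}$ such that $|e\cdot\omega|\le dN^{-\alpha}$ on $\mathcal K'$,
while $e\cdot\omega_*>N^{-\alpha/2}$ for some $\omega_*\in\Gamma$. Let $A$ be the
area of $\mathcal K'\cap e^\perp$. The central section of a symmetric convex
body is the largest among its parallel sections, so
$|\mathcal K'|\le2dN^{-\alpha}A$. The double cone over this section with vertices
$\pm\omega_*$ gives $|\mathcal K|\ge2N^{-\alpha/2}A/d$. Thus
$|\mathcal K'|\le d^2N^{-\alpha/2}|\mathcal K|$. All these volumes lie between
$|B(0,N^{-\alpha})|$ and $|B(0,1)|$, which proves the claim.

\step{Step 2. Reaching any given level with a smaller weight.}
We construct weights $\lambda_0\ge\lambda_1\ge\cdots$, depending only on
$\epsilon,d,\kappa,\delta$, such that
\begin{equation}\label{equ-loc}
\E Z_{b_j}(\lambda_j,1)\le C_d\,\epsilon\lambda_j+o(1).
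\end{equation}
For $j=0$ take any admissible weight and use \eqref{equ-start}. Given
$\lambda_j$, define for $0\le l\le2d$
\[
\lambda_{j,0}=\lambda_j,\qquad\theta_{j,l}=2^{-j}\epsilon\lambda_{j,l},\qquad
\lambda_{j,l+1}=c_0\theta_{j,l}^2/(2d),
\]
and put $\lambda_{j+1}=\lambda_{j,2d}$.

Fix a typical pair $(I,\rho)$. Go through the windows of stage $j$ in
decreasing order, starting with $\Gamma=\mathbb S^{d-1}$ and $l=0$. In phase $l$
use the weight $\lambda_{j,l}$ and the threshold $\theta_{j,l}$. As soon as the
phase has contained $\theta_{j,l}/\eta$ active windows, reduce $\Gamma$ by them,
lower the weight by \eqref{equ-low}, and begin phase $l+1$. By Step~1, $l$ never
exceeds $2d$.

The subspaces of the stage are constant on $I$. So in phase $l\ge1$, at every
time in $I$, the directions outside $\Gamma$ have gain at least
$\theta_{j,l-1}^2/(2d)$. In phase $0$ there are no such directions.
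Proposition~\ref{prop-win}(ii), with $\chi=1$ and $b=a$, therefore applies to the
inactive windows. We use part (i) for the active ones. During one phase
$\overline Z$ increases by at most $(2d+1)\theta_{j,l}+o(1)$. During the stage,
$\overline Z/\lambda$ thus increases by at most $(2d+1)^22^{-j}\epsilon+o(1)$.
Summing over the stages proves \eqref{equ-loc}.

\step{Step 3. Continuing with a fixed weight.}
The weight $\lambda_j$ decreases faster than $b_j$, whereas Step~4 requires a
level much smaller than the weight. We obtain one by reusing the gains of
earlier stages. These gains depend on time, so some times must be discarded.

Let $b=b_j$. Let $\Gamma(t,\rho)$ be a compact set of directions, determined by
the history at level $b$, outside which the gain is at least $\varsigma$. Put
$\lambda=\min\{\lambda_j,c_0\varsigma\}$. Choose integers $q\ge1$ and $n$, and a
threshold $\theta$, with
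\begin{equation}\label{equ-par}
b':=b_{j+q}\le\epsilon\lambda,\qquad n\ge q/\epsilon,\qquad
\theta=\epsilon\lambda/(qn).
\end{equation}
Call $(t,\rho)$ \emph{quiet} if fewer than $\theta/\eta$ windows in $(b',b]$ are
$\theta$-active for $\Gamma(t,\rho)$. We construct $\chi(t,\rho)\in\{0,1\}$ with
\begin{equation}\label{equ-tail}
\E Z_{b'}(\lambda,\chi(\cdot,\rho))\le C_d\,\epsilon\lambda+o(1),\qquad
\E[\ind_{\rm quiet}(1-\chi)]\le d\epsilon .
\end{equation}

Start from $\chi=1$ and \eqref{equ-loc}, and treat the $q$ stages in turn. At
the beginning of each stage, $\chi$ will have two properties. On $I$ it depends
on $\rho$ only through the atom at the current level. On each $b$-interval, for
fixed $\rho$, it is a function of the history at level $b$.

Let $\mathcal D(\rho)$ be the set of $t\in I$ for which fewer than $\theta/\eta$
windows of the present stage are active for $\Gamma(t,\rho)$. It contains the
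quiet times. Choose $t_1,\dots,t_n\in I$, and for $\mathcal I\subset\{1,\dots,n\}$
put
\[
\chi_{\mathcal I}(t,\rho)=\chi(t,\rho)\,\ind\Bigl\{\Gamma(t,\rho)\subset
d\conv\Bigl(\{0\}\cup\bigcup_{i\in\mathcal I}\pm\Gamma(t_i,\rho)\Bigr)\Bigr\}.
\]
The new cutoff is $\chi_{\mathcal I}$ with
$\mathcal I=\{i:t_i\in\mathcal D(\rho)\}$. This index set is determined by the
atom at the end of the stage. So the two properties are preserved.

Suppose that $t,t_1,\dots,t_n$ are independent and uniform in $I$, and fix
$\rho$. Apply the fact from Step~1 to the union of the sets $\Gamma$ at those of
the $n+1$ times that lie in $\mathcal D(\rho)$. It shows that at most $d$ of these
sets fail to lie in $d$ times the symmetric convex hull of the others. By
symmetry, the probability that $t$ lies in $\mathcal D(\rho)$ and is discarded is
at most $d/(n+1)$. Average over $\rho$, and fix $t_1,\dots,t_n$ for which this
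bound holds. Summing over the stages gives the second part of \eqref{equ-tail}.

Proposition~\ref{prop-win} applies to each of the $2^n$ cutoffs
$\chi_{\mathcal I}\le\chi$, and hence typically to the selected one. At most
$n\theta/\eta$ windows of the stage are active for some $\Gamma(t_i,\rho)$ with
$i\in\mathcal I$. For these we use part (i). In any other window,
$|\pi_{W_{a,\theta}}\omega|\le dN^{-\alpha/2}$ on $\Gamma(t,\rho)$ for every
retained time $t$, so part (ii) applies. The total increase over the $q$ stages
is at most $(2d+1)qn\theta+o(1)$. This proves the first part of
\eqref{equ-tail}.

\step{Step 4. Passage to the unit scale.}
We show that, in the setting of Step~3,
\begin{equation}\label{equ-fin}
\E\Bigl[\ind_{\rm quiet}\int_{|y|\le R}h^\rho(t,y)\,dy\Bigr]
\le C(d,T,R)\,\epsilon+o(1).
\end{equation}
Put $m_\rho=\mu(B(\rho,N^{2b'}))$. Since $\int m_\rho\,d\rho\le CN^{4db'}$,
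typically $|c(\rho)|^2\ge N^{-5db'}m_\rho$. Typically also $m_\rho\ge N^{-3d}$,
and $F_1[u(0)](\rho)\ge|c(\rho)|^2/4$ because
$\langle u(0),\phi_\rho\rangle-c(\rho)$ tends to zero in $L^2(d\rho)$.

Repeat the proof of Lemma~\ref{lem-model} on $[0,T]$, in the frame of $\rho$,
using the wave packets in $B(\rho,N^{2b'})$. We get a free solution $v$ with
$\norm v_2\le1$. It approximates $m_\rho^{-1/2}u^\rho$ in the sense of that lemma
on $|y|+|\zeta|\le N^{3b'/2}$, for $N^{-b'}\le r\le1$, with error
$CN^{16b'-2\kappa}\le N^{-\kappa}$. At $t=0$ the error is negligible, so
$F_1[v(0)](0,0)\ge N^{-5db'}/8$.

Apply Lemma~\ref{lem-step} with $r=N^{-b'}$, $r'=1$, $\Xi=W=\{0\}$, $Y=1$, $t=0$
and $g=\chi(\cdot,\rho)h^\rho$. By \eqref{equ-sub} with $\varrho=1/L$, the left
side is at least $\lambda w_1[g](0,0,0)-5db'-o(1)$. For $s\in[0,T]$, the atom of
level $b'$ of $(s,\rho)$ has mass at most $m_\rho$, and its region
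\eqref{equ-Z} contains the region of $\M_r$. Hence
$\log_N\M_r(s)\le Z_{b'}+o(1)$. If $\dist(s,[0,T])>Lr^2$, then $w_r[g]=o(1)$ and
$\log_N\M_r(s)=o(1)$. Since $P_{1/2}\le1$, we obtain
\[
\lambda\,w_1[g](0,0,0)\le5db'+\int_0^TZ_{b'}(\lambda,\chi(\cdot,\rho))\,ds+o(1)
\]
for typical $\rho$. Integrate in $\rho$, and use \eqref{equ-par},
\eqref{equ-tail} and the lower bound for $k$. This gives \eqref{equ-fin}.

\step{Step 5. Conclusion.}
We apply Steps~3 and~4 in $2d+1$ rounds. The first has $b=1$,
$\Gamma=\mathbb S^{d-1}$ and $\varsigma=1$. After a round with parameters
$b',\theta$, the next starts at level $b'$ with $\varsigma=\theta^2/(2d)$. If
$(t,\rho)$ was not quiet, we reduce $\Gamma(t,\rho)$ by its active windows in
$(b',b]$. Otherwise we leave it unchanged. The strengths decrease from round to
round, so the hypotheses of Step~3 hold each time.

These rounds, and Step~2 up to the last level reached, involve finitely many
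weights, strengths and thresholds. None of them depends on $\eta$, $\alpha$ or
$N$. This justifies the order in which the parameters were chosen.

By Step~1, every $(t,\rho)$ is quiet in at least one round. Summing
\eqref{equ-fin} over the rounds and using \eqref{equ-h2}, we get
$\gamma/T\le C(d,T,R)\epsilon+o(1)$. This is false for small $\epsilon$, and
Proposition~\ref{prop-main} follows.\qed

\section{Sufficient conditions}
In this section $E$ is $T$-thick. We write $\widetilde\Ob_T$ for the observation
\eqref{equ-obs} with $U$ in place of $U_m$.

\subsection{Localized data and uniqueness}
\begin{proposition}\label{prop-loc}
Let $0\le m\le1$ and $\delta,\kappa>0$, and let $N$ be sufficiently large. Let
$\Omega\subset\R^{2d}$ be measurable with diameter at most $N$. If $0<m<1$,
assume also that $|\rho|\ge N^\kappa$ on $\Omega$. Then
\[
\norm f_2^2\le N^\delta\bigl(\widetilde\Ob_T(f)+\mu_f(\Omega^c)\bigr)
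\qquad(f\in L^2(\R^d)).
\]
\end{proposition}
\begin{proof}
We may assume $\norm f_2=1$ and $\mu_f(\Omega^c)\le N^{-\delta}$. For $m<1$, apply
Proposition~\ref{prop-main} to $h=\ind_{[0,T]\times E}$ on $[0,\lceil T\rceil]$.
Condition \eqref{equ-h2} follows from \eqref{equ-tt}. Condition \eqref{equ-h1}
is trivial for $m=0$. For $0<m<1$ it follows from \eqref{equ-far}, with a
smaller $\kappa$.

Let $m=1$. Then $\mu_{U(t)f}$ is the image of $\mu_f$ under the flow, which is a
rotation. Split $[0,T]$ into intervals of length at most $1/2$. One of them
carries a fixed part of the $\mu_f$-average of \eqref{equ-tt}, and we may
translate it so that it starts at $0$. On this interval, Mehler's formula gives
\[
|U(t)f(x)|^2=(\cos2t)^{-d}|e^{is\Delta}f(x/\cos2t)|^2,\qquad s=\tfrac12\tan2t .
\]
Moreover $x_\rho(t)=(x+2s\xi)\cos2t$ for $\rho=(x,\xi)$, and
$1/2\le\cos2t\le1$. Apply Proposition~\ref{prop-main} with $m=0$, radius $2R$,
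and $h(s,y)=\ind_E(y\cos2t)$ on the corresponding interval of $s$.
\end{proof}

\begin{lemma}\label{lem-uc}
Let $0<m\le1$ and $f\in L^2$. If $\ind_EU_m(t)f=0$ on a time interval, then $f=0$.
\end{lemma}
\begin{proof}
The function $t\mapsto\ind_EU_m(t)f$ is holomorphic in the lower half-plane and
continuous up to the real line. So it vanishes identically. The spectrum of
$H_m$ is discrete, and time averages show that each eigenspace component of $f$
vanishes on $E$. Note that $|E|>0$. For $d\ge2$, eigenfunctions are real analytic
on the connected set $\R^d\setminus\{0\}$, so each component is zero. For $d=1$,
use uniqueness for the ordinary differential equation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-m}}
We may assume $\varepsilon<1$. Write
$\norm f_{-\nu}=\norm{(1+H_m)^{-\nu}f}_2$. Choose $\tau>0$ so small that $E$ is
$T'$-thick for $T'=T-2\tau$.

\step{Step 1. A time filter.}
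For $\beta\in C_c^\infty(\R)$ and $\Lambda\ge1$, we have
\begin{equation}\label{equ-filt}
\Ob_{T'}\bigl(U_m(\tau)\beta(H_m/\Lambda)f\bigr)^{1/2}
\le C\,\Ob_T(f)^{1/2}+C\Lambda^{-1}\norm f_{-1}.
\end{equation}
Indeed, $\beta(H_m/\Lambda)=\int\Lambda\check\beta(\Lambda s)U_m(s)\,ds$ for a
Schwartz function $\check\beta$. Insert a smooth cutoff supported in $|s|<\tau$
and equal to one near zero. The retained part gives the first term, by
Minkowski's inequality. The remaining kernel and its derivative are
$O(\Lambda^{-1})$ in $L^1$. One integration by parts gives the second term.

\step{Step 2. The case $0<m\le1$.}
Let $g$ be normalized, with spectrum in $[\Lambda/2,2\Lambda]$. Then
$\int\jp\rho^{2m}d\mu_g\le C\Lambda$, and
\[
|\langle g,\phi_\rho\rangle|\le2\Lambda^{-1}\norm{H_m\phi_\rho}_2
\le C\Lambda^{-1}\jp\rho^2 .
\]
So $\mu_g(\Omega^c)\le C/\Lambda$ for
$\Omega=\{\Lambda^{1/(2d+4)}\le|\rho|\le\Lambda^{1/m}\}$. Apply
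Proposition~\ref{prop-loc} with small $\delta$, and \eqref{equ-cmp} if $m<1$. For
large $\Lambda$ this gives
\begin{equation}\label{equ-shell}
\norm g_2^2\le\Lambda^\varepsilon\,\Ob_{T'}(g).
\end{equation}
Apply this and \eqref{equ-filt} to a dyadic spectral decomposition of $f$, and
sum. We get
\[
\norm f_{-\varepsilon}\le C\,\Ob_T(f)^{1/2}+C\norm f_{-1}.
\]
If \eqref{equ-loss} fails, there are $f_n$ with $\norm{f_n}_{-\varepsilon}=1$ and
$\Ob_T(f_n)\to0$. Since $H_m$ has compact resolvent, a subsequence converges for
$\norm\cdot_{-1}$. Its limit $f$ is nonzero by the last inequality. For
$\vartheta\in C_c^\infty(0,T/2)$, the vectors $\int\vartheta(s)U_m(s)f_n\,ds$
converge in $L^2$, and the limit has zero observation on $(0,T/2)$. By
Lemma~\ref{lem-uc}, $\int\vartheta(s)U_m(s)f\,ds=0$ for every $\vartheta$. Hence
$f=0$, a contradiction.

\step{Step 3. The case $m=0$.}
Let $g$ have spectrum in $[0,2\Lambda]$. Take a smooth partition
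$\sum\psi_j^2=1$ of $\R^d$ at scale $\Lambda$. Duhamel's formula gives
\[
\sum_j\norm{[U(t),\psi_j]g}_2^2\le C\Lambda^{-1}\norm g_2^2\qquad(0\le t\le T).
\]
Each $\psi_jg$ is localized in a phase space ball $\Omega_j$ of radius $C\Lambda$,
with $\sum_j\mu_{\psi_jg}(\Omega_j^c)\le C\Lambda^{-1}\norm g_2^2$. Summing
Proposition~\ref{prop-loc} over $j$ proves \eqref{equ-shell} for all such $g$.
With \eqref{equ-filt} we obtain, for large $n$,
\[
\norm{\varphi(2^{-n}H_0)f}_2\le C2^{n\varepsilon/2}\Ob_T(f)^{1/2}+C2^{-n/2}\norm f_{-1}.
\]
Write $f$ as $\varphi(2^{-n_0}H_0)f$ plus the successive differences of these
low-pass parts. Then
\[
\norm f_{-\varepsilon}\le C_{n_0}\Ob_T(f)^{1/2}+C2^{-n_0/2}\norm f_{-1}.
\]
For large $n_0$ the last term is absorbed.\qed

\subsection{Removal of the loss for regular sets}\label{sec-reg}
Assume now that $E$ also satisfies \eqref{equ-reg}. We prove \eqref{equ-obs}. For
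a bounded function $g$ on $\R^d$ put $\mathcal G_g=\int_0^TU(t)^*gU(t)\,dt$.

\step{Step 1. Approximation by a smooth observation function.}
We have
\[
\ind_E*\gamma_r-\ind_E*\gamma_{2r}=(\ind_E-\ind_E*\gamma_{\sqrt3r})*\gamma_r .
\]
By \eqref{equ-reg}, the first factor on the right is $O(r^{2s/(d+2)})$ in
$L^{(d+2)/2}(Q)$, uniformly in $Q$. This exponent is dual to $p/2$. Apply
\eqref{equ-marg} and Lemma~\ref{lem-dec}, and sum over dyadic scales. We obtain
\begin{equation}\label{equ-app}
\norm{\mathcal G_{\ind_E}-\mathcal G_{\ind_E*\gamma_r}}_{2\to2}\le Cr^{s/(d+2)}
\qquad(0<r\le1).
\end{equation}

\step{Step 2. Localization in phase space.}
Take a smooth partition $\sum\vartheta_j^2=1$ of $\R^{2d}$ at scale $M$, and put
$f_j=\int\vartheta_j(\rho)\langle f,\phi_\rho\rangle\phi_\rho\,d\rho$. Note that
\[
0\le1-\sum_j\vartheta_j(\rho)\vartheta_j(\rho')\le CM^{-2}|\rho-\rho'|^2 .
\]
So \eqref{equ-gab} and Schur's test give
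\[
\Bigl|\sum_j\langle\mathcal G_gf_j,f_j\rangle-\langle\mathcal G_gf,f\rangle\Bigr|
\le CM^{-2}\norm g_{C^{2d+3}}\norm f_2^2 .
\]
For $g=1$ this says that $\sum\norm{f_j}_2^2=(1+O(M^{-2}))\norm f_2^2$. Next take
$g=\ind_E*\gamma_r$ with $r=M^{-1/(2d+3)}$, and use \eqref{equ-app}. For some
$\nu\in(0,1)$,
\[
\sum_j\widetilde\Ob_T(f_j)\le\widetilde\Ob_T(f)+CM^{-\nu}\norm f_2^2 .
\]
Let $\Omega_j$ be the $M$-neighborhood of the support of $\vartheta_j$. By
\eqref{equ-gab}, $\sum_j\mu_{f_j}(\Omega_j^c)\le CM^{-2}\norm f_2^2$.

Proposition~\ref{prop-loc}, with $N=CM$ and $\delta=\nu/2$, applies to every $j$
outside a finite set $\mathcal J$. This set is empty if $m=0$ or $m=1$. Sum over
$j$. The errors are $O(M^{-\nu/2})\norm f_2^2$, and they are absorbed once $M$ is
fixed large enough. Thus
\begin{equation}\label{equ-cpt}
\norm f_2^2\le C\,\widetilde\Ob_T(f)+C\sum_{j\in\mathcal J}\norm{f_j}_2^2 .
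\end{equation}
For $m=0$ and $m=1$ this is \eqref{equ-obs}.

\step{Step 3. Removal of the compact remainder.}
Let $0<m<1$. By \eqref{equ-cpt} and \eqref{equ-cmp}, for some $\nu>0$,
\[
\norm f_2^2\le C\,\Ob_T(f)+C\int\jp\rho^{-\nu}d\mu_f .
\]
The last term tends to zero along weakly null sequences. If \eqref{equ-obs}
failed, a normalized sequence with $\Ob_T(f_n)\to0$ would therefore have a
nonzero weak limit point $f$ with $\Ob_T(f)=0$. This contradicts
Lemma~\ref{lem-uc}.

\section{Necessary conditions and completion of the proof}
\subsection{Gaussian packets}
\begin{proposition}\label{prop-nec}
A measurable set that is observable in time $T$ is $T$-thick.
\end{proposition}
\begin{proof}
Test \eqref{equ-obs} with $f=\tau_\rho\phi$. Using \eqref{equ-cmp} when $0<m<1$,
we find $c>0$ such that $\widetilde\Ob_T(f)\ge c$ for all large $|\rho|$. By
Lemma~\ref{lem-wp}, $|U(t)f(x)|^2\le C\jp{x-x_\rho(t)}^{-d-1}$. Hence
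\begin{equation}\label{equ-nec}
c\le C\int_0^T|E\cap B(x_\rho(t),R)|\,dt+C/R .
\end{equation}
For large $R$ this gives \eqref{equ-tt} outside a bounded set of $\rho$. The
remaining trajectories stay in a bounded region, and $|E|>0$. So \eqref{equ-tt}
holds for them too, after enlarging $R$ and decreasing $\gamma$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm-r} and Corollary~\ref{cor}}
Theorem~\ref{thm-r} follows from Proposition~\ref{prop-nec} and
Section~\ref{sec-reg}.

A thick set is $T$-thick for every $T$ and every $m$. If $m\le1/2$, then
$|\nabla V|\le1$, so a trajectory that starts at rest at $x$ stays in $B(x,T^2)$
up to time $T$. In this range every $T$-thick set is therefore thick. With
Theorem~\ref{thm-r}, this proves Corollary~\ref{cor}(i).

For (ii), sufficiency is Theorem~\ref{thm-m}. Conversely, suppose that
\eqref{equ-loss} holds for $m=0$. Its left side takes the same positive value on
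all translates $\phi(\cdot-x)$. So \eqref{equ-nec} holds for $\rho=(x,0)$,
uniformly in $x$. Since $x_\rho(t)=x$, the set $E$ is thick.\qed

\end{document}
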